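\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bN}{\mathbf N}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}

\title[Optimal regularity of the projected image]
{Optimal regularity of the projected image of a constraint map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In their work on constraint maps \cite{FKS24}, Figalli, Kim, and Shahgholian studied continuous solutions of
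\[
\Delta\bu=-D^2\rho(\bu)[D\bu,D\bu]\,\nabla\rho(\bu)\,\chi_{\{\bu\in\partial M\}}
\quad\text{in }\Omega\subset\R^n,
\]
where $\rho$ is the signed distance to the boundary of a domain $M\subset\R^m$. Let $\Pi$ be the nearest point projection onto $\partial M$. They showed that the third derivatives of $\Pi\circ\bu$ lie in BMO and are bounded near regular free boundary points, and they treated singular points when $n=2$. The optimal regularity of $\Pi\circ\bu$ remained open. We prove that $\Pi\circ\bu\in C^{2,1}_{\mathrm{loc}}$ in every dimension whenever $\partial M$ is of class $C^{3,1}$, with no assumption on the free boundary. Both exponents are sharp. The result follows from a property of the scalar obstacle problem: the deviation of the contact set from a half-space, the empty set, or the whole space satisfies a Dini condition, uniformly over all centers at which the right-hand side stays away from zero. Consequently, even Calder\'on--Zygmund operators send the contact force to bounded functions. The proof adapts the logarithmic-scale equation and the two-regime argument of Du, Tang, and Wang.
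\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Figalli, Kim, and Shahgholian \cite{FKS24} investigated the higher regularity of constraint maps. These are critical points of the energy
\[
\mathcal E(\bu;\Omega)=\int_\Omega|D\bu|^2\,dx
\]
among maps from an open set $\Omega\subset\R^n$ into the closure of a domain $M\subset\R^m$. Let $\rho$ be the signed distance to $\partial M$, positive in $M$, and put $\nu=\nabla\rho$. A continuous constraint map solves
\begin{equation}\label{eq:system}
\Delta\bu=-g\,\nu(\bu)\,\chi_{\{\bu\in\partial M\}}\quad\text{in }\Omega,
\qquad
g=\sum_{i=1}^nD^2\rho(\bu)[\partial_i\bu,\partial_i\bu].
\end{equation}
Thus $\bu$ is harmonic where it avoids $\partial M$, and it is a harmonic map into $\partial M$ in the interior of the contact set. The problem goes back to Hildebrandt \cite{Hil72} and Tomi \cite{Tom72}, and the partial regularity of minimizers is due to Duzaar and Fuchs \cite{DF86,Duz87}.

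For smooth targets, continuous solutions are of class $C^{1,1}$ \cite{FKS24}. Liu \cite{Liu26} recently identified $C^{1,1}$ as the sharp regularity of $\partial M$ for this conclusion in the case of minimizers. The Hessian of $\bu$ jumps across the free boundary, but the jump points in the direction $\nu(\bu)$. One therefore expects the first term of the decomposition
\[
\bu=\Pi\circ\bu+(\rho\circ\bu)\,\nu(\bu),
\]
in which $\Pi$ is the nearest point projection onto $\partial M$, to have one more derivative than $\bu$. It was shown in \cite{FKS24} that this \emph{projected image} is at best of class $C^{2,1}$, that its third derivatives belong to BMO, and that they are bounded near the regular part of the free boundary. Singular free boundary points were treated there only for $n=2$. The survey of Figalli, Guerra, Kim, and Shahgholian lists the general question among its open problems, and says of $\Pi\circ\bu$ in \cite[Section~1]{FGKS26}:
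\begin{center}
\begin{minipage}{0.88\textwidth}
\centering
\emph{``it is not known what the optimal regularity of this map is''.}
\end{minipage}
\end{center}
We show that the answer is $C^{2,1}$ in all dimensions.

Let us first recall the relevant scalar theory. The distance $w=\rho\circ\bu$ solves the obstacle problem
\begin{equation}\label{eq:obstacle}
\Delta w=g\,\chi_{\{w\ne0\}}.
\end{equation}
The $C^{1,1}$ estimate for nonnegative solutions is due to Frehse \cite{Fre72}, and the sign condition was removed in \cite{CKS00,ALS13}. When $g>0$, Caffarelli \cite{Caf77,Caf98} divided the free boundary into regular points, near which it is a $C^{1,\alpha}$ hypersurface, and singular points, at which the contact set has density zero. For the structure of the singular set we refer to \cite{Wei99,Mon03,FS19,CFL22,CFLW26} and to the monograph \cite{PSU12}.

These results do not by themselves control the projected image. Up to bounded terms, $D^3(\Pi\circ\bu)$ consists of singular integrals of the contact force $g\chi_{\{w=0\}}$ with even kernels. The $C^{1,1}$ estimate for $w$ bounds such an integral when the angular part of the kernel is a spherical harmonic of degree two, but harmonics of degree four occur here as well. Even singular integrals of the characteristic function of a $C^{1,\alpha}$ domain are bounded \cite{BC93,MOV09}, but the bound depends on the $C^{1,\alpha}$ character of the domain, which degenerates at the singular set. Near a singular point the contact set may have infinitely many components \cite{Sch77}. Moreover, $g$ may vanish or change sign, and at its zeros the division into regular and singular points is unavailable.

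\subsection{The main results}

Throughout, $n,m\ge2$. The open ball of center $x$ and radius $r$ is $B_r(x)$, with $B_r=B_r(0)$, and $\sigma$ is the rotation-invariant probability measure on $\Sn$. If $\partial M$ is of class $C^{3,1}$, it has an open tubular neighborhood $\cU$ on which $\rho\in C^{3,1}_{\mathrm{loc}}$ and $\Pi(y)=y-\rho(y)\nu(y)$. Since $\Pi$ is constant on normal segments,
\begin{equation}\label{eq:Pi}
\Pi\in C^{2,1}_{\mathrm{loc}}(\cU;\R^m),
\qquad
D\Pi(y)\nu(y)=0\quad\text{for }y\in\cU.
\end{equation}
We use the classical fact that a continuous $W^{1,2}_{\mathrm{loc}}$ map whose distributional Laplacian is a function with $|\Delta\bu|\le C|D\bu|^2$ is of class $C^1$; see \cite[Chapter~VI]{Gia83}.

\begin{theorem}[Optimal regularity of the projected image]\label{thm:main}
Let $\partial M$ be of class $C^{3,1}$, and let $\bu\in W^{1,2}_{\mathrm{loc}}(\Omega;\R^m)$ be a continuous weak solution of \eqref{eq:system} with values in $\cU$. Then $\Pi\circ\bu\in C^{2,1}_{\mathrm{loc}}(\Omega;\R^m)$. More precisely, suppose that $B_{2R}(x_0)\Subset\Omega$, that $\bu(B_{2R}(x_0))$ lies in a compact set $\mathcal K\subset\cU$, and that $R|D\bu|\le L$ in $B_{2R}(x_0)$. Then
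\begin{equation}\label{eq:main}
\|D^3(\Pi\circ\bu)\|_{L^\infty(B_R(x_0))}\le CR^{-3},
\end{equation}
where $C$ depends only on $n$, $m$, $M$, $\mathcal K$, and $L$.
\end{theorem}

\begin{remark}
The conclusion cannot be improved to $C^3$, as was already known from \cite{FKS24}. Let $M$ be the exterior of the unit disk, and set $\bu(x)=(\cos x_1,\sin x_1)$ for $x_1\le0$ and $\bu(x)=(1,x_1)$ for $x_1\ge0$. This map solves \eqref{eq:system}. The polar angle of $\Pi\circ\bu$ equals $x_1$ on one side and $\arctan x_1$ on the other, so its third derivative jumps.
\end{remark}

\begin{remark}
The hypothesis on the target is necessary when $n\ge m$. Suppose that $\partial M\in C^2$ and that the conclusion holds. A linear surjection $\R^n\to\R^m$ solves \eqref{eq:system} on the preimage of $M\cap\cU$. Hence $\Pi$ and $\nu(y)=(y-\Pi(y))/|y-\Pi(y)|$ are locally $C^{2,1}$ in $M\cap\cU$. Restricting $\Pi$ to level sets of $\rho$ gives local $C^{2,1}$ parametrizations of $\partial M$ in which the normal is also $C^{2,1}$. Therefore $\partial M\in C^{3,1}$.
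\end{remark}

Theorem~\ref{thm:main} rests on an estimate for the scalar problem. For a solution $w$ of \eqref{eq:obstacle}, let
\[
\Lambda(w)=\{w=0,\ Dw=0\},
\]
which differs from $\{w=0\}$ by a null set. Let $\mathcal Z$ be the family consisting of $\emptyset$, $\R^n$, and the half-spaces $\{y\cdot e\le0\}$ with $e\in\Sn$. Define
\[
\beta_w(x,r)=\inf_{Z\in\mathcal Z}
\frac{\bigl|\bigl(\Lambda(w)\mathbin{\triangle}(x+Z)\bigr)\cap B_r(x)\bigr|}{|B_r|},
\]
where $\triangle$ is the symmetric difference. Clearly
\begin{equation}\label{eq:beta-basic}
\beta_w(x,r)\le1,
\qquad
\beta_w(x,r)\le(s/r)^n\beta_w(x,s)\quad\text{for }r\le s.
\end{equation}

\begin{theorem}[Dini estimate for the contact set]\label{thm:dini}
Let $0<\alpha\le1$, and let $w$ solve \eqref{eq:obstacle} in $B_2$ in the sense of distributions, where $g$ is any function such that
\[
\|w\|_{L^\infty(B_2)}+\|g\|_{C^{0,\alpha}(B_2)}\le L.
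\]
Then, for every $x\in B_1$ with $g(x)\ne0$,
\begin{equation}\label{eq:dini}
\int_0^1\beta_w(x,r)\,\frac{dr}r\le C_{n,\alpha}\log\frac{2L}{|g(x)|}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:even}
Let $w$ and $g$ be as in Theorem~\ref{thm:dini}, and let $K\in L^\infty(\Sn)$ be even with $\int_{\Sn}K\,d\sigma=0$. Then, for all $x\in B_1$ and $0<\varepsilon<1$,
\begin{equation}\label{eq:even}
\left|\int_{\varepsilon<|y|<1}\frac{K(y/|y|)}{|y|^n}\,
(g\chi_{\Lambda(w)})(x+y)\,dy\right|
\le C_{n,\alpha}L\|K\|_{L^\infty(\Sn)}.
\end{equation}
Moreover, the integral converges as $\varepsilon\to0$ at every $x\in B_1$.
\end{corollary}

No sign is imposed on $w$ or on $g$. Evenness of $K$ is needed: for $w=\frac12(x_n)_+^2$ and $K(\omega)=\omega_n$, the integral diverges at the origin.

The earlier result closest to Theorem~\ref{thm:dini} is due to Chen, Feng, Li, and Wang \cite[Section~3]{CFLW26}. For a class of solutions that includes those of \eqref{eq:obstacle} with $g\equiv1$, they bound $\int_{\Lambda\cap B_r(x)}|y-x|^{-n}\,dy$ when $x$ is a singular point. Singular points form a null set, so an $L^\infty$ estimate requires the remaining centers. A center close to the singular set sees a thin contact set over an arbitrarily long range of scales, and may see a half-space only afterwards. Theorem~\ref{thm:dini} gives a bound that is independent of the length of this range, and its dependence on $g(x)$ is mild enough to allow zeros of $g$ in Corollary~\ref{cor:even}.

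\subsection{Proof strategy and organization}

We follow the scheme by which Du, Tang, and Wang \cite{DTW26} obtained Hessian bounds for the system $\Delta\bu=\bu/|\bu|$. They project the rescaled solution onto harmonic quadratics, a device that originates in \cite{ASW10,ALS13,IMN17}, and derive an exact equation for the coefficient $q$ in the variable $t=-\log r$. In one regime the forcing term makes $|q|$ decrease. In the other it is integrable because of a cancellation by parity. A crossing scale joins the two.

For \eqref{eq:obstacle} with $g\equiv1$, the equation for the coefficient is
\[
q''-(n+2)q'=-[\chi_{\Lambda_t}]_2,
\]
where $\Lambda_t\subset\Sn$ is the rescaled slice of the contact set at radius $e^{-t}$ and $[\,\cdot\,]_2$ is the quadratic coefficient. We use this equation in the opposite direction to \cite{DTW26}: a bound for $q$ yields integrability of the forcing term. While the solution is close to a quadratic polynomial, a corrected version of $|q|^2$ decreases at a rate comparable to $\sigma(\Lambda_t)$. This sign also underlies Monneau's formula \cite{Mon03} and the arguments of \cite{CFL22,CFLW26}. It controls the whole measure of $\Lambda_t$, and hence its components of every degree.

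The role of the second regime is played by scales at which the solution is close to a half-space solution. There $\beta_w$ decays geometrically, and even kernels cancel on half-spaces. To join the regimes, we stop at the first scale at which the solution is flat or $|q|$ is very large. In the latter case the contact set decays geometrically, by an argument of Andersson, Lindgren, and Shahgholian \cite{ALS13}. Before the stopping scale, a form of Weiss's formula \cite{Wei99} shows that the set of $t$ outside the polynomial regime has bounded measure. This way of counting scales is familiar from quantitative stratification \cite{CN13}.

Section~\ref{sec:profiles} derives the differential inequalities in logarithmic scale, and Section~\ref{sec:flat} treats the half-space regime. Section~\ref{sec:dini} proves Theorem~\ref{thm:dini} and Corollary~\ref{cor:even}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:final}.

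\section{Scale profiles and the quadratic coefficient}\label{sec:profiles}

In Sections~\ref{sec:profiles}--\ref{sec:dini} the exponent $\alpha\in(0,1]$ is fixed. Constants denoted by $C$ depend only on $n$ and $\alpha$, and those denoted by $C_n$ only on $n$. We write $\Gamma$ for the fundamental solution of the Laplacian, and
\[
v_r(x)=r^{-2}v(rx).
\]

\subsection{Basic properties of solutions}

A \emph{solution with right-hand side $f$}, where $f$ is continuous, is a locally bounded function $v$ with $\Delta v=f\chi_{\{v\ne0\}}$ in the sense of distributions. It belongs to $W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$, so it is $C^1$ and $\Lambda(v)$ is relatively closed. The gradient of a Sobolev function vanishes almost everywhere on each of its level sets \cite[Section~4.2.2]{EG15}. Hence
\begin{equation}\label{eq:level}
\Delta v=f\,(1-\chi_{\Lambda(v)})\quad\text{a.e.},
\qquad
D^2v=0\quad\text{a.e. on }\Lambda(v).
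\end{equation}
The first two lemmas are standard.

\begin{lemma}\label{lem:basic}
\textup{(i)} A locally bounded sequence of solutions whose right-hand sides tend to $1$ locally uniformly has a subsequence that converges in $C^1_{\mathrm{loc}}$ to a solution with right-hand side $1$.

\textup{(ii)} If $v$ is a solution in $B_r(x)$ with $f\ge\frac12$ and $\|v\|_{L^\infty(B_r(x))}<r^2/(16n)$, then $v\equiv0$ in $B_{r/2}(x)$.
\end{lemma}

\begin{proof}
(i) By the $W^{2,p}$ estimates, a subsequence $v^k$ converges in $C^1_{\mathrm{loc}}$ to some $v\in W^{2,p}_{\mathrm{loc}}$. A point outside $\Lambda(v)$ has a neighborhood that misses $\Lambda(v^k)$ for large $k$, so $\Delta v=1$ near it. Since $D^2v=0$ a.e.\ on $\Lambda(v)$ and $\{v=0\}\setminus\Lambda(v)$ is null, $v$ is a solution.

(ii) Suppose that $v(y)>0$ for some $y\in B_{r/2}(x)$. The function $v-|\cdot-y|^2/(4n)$ is subharmonic in $\{v>0\}\cap B_{r/2}(y)$, positive at $y$, and nonpositive where $v=0$. It is therefore positive somewhere on $\partial B_{r/2}(y)$, contrary to the bound on $v$. Thus the subharmonic function $v$ is nonpositive in $B_{r/2}(x)$, and either $v\equiv0$ or $v<0$ there. In the second case $\Delta v\ge\frac12$ in $B_{r/2}(x)$, which forces $v(x)\le-r^2/(16n)$. This is again excluded.
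\end{proof}

\begin{lemma}[\cite{CKS00}; see {\cite[Theorem~3.22]{PSU12}}]\label{lem:classification}
Let $v\not\equiv0$ be a solution in $\R^n$ with right-hand side $1$ that is homogeneous of degree two. Then $v=\frac12(x\cdot e)_+^2$ for some $e\in\Sn$, or $v$ is a homogeneous quadratic polynomial with $\Delta v=1$.
\end{lemma}

\subsection{The quadratic projection and normalized solutions}

We adopt the notation of \cite{DTW26}. Let $\mathcal X$ be the space of symmetric trace-free $n\times n$ matrices with the Frobenius inner product. For $H\in\mathcal X$ set $Q_H(x)=x^THx$, so that $|Q_H(x)|\le|H||x|^2$. With $\kappa_n=2/(n(n+2))$, one has
\[
\int_{\Sn}Q_HQ_{H'}\,d\sigma=\kappa_n\langle H,H'\rangle,
\qquad
\Delta_{\Sn}Q_H=-2nQ_H.
\]
For $G\in L^1(\Sn)$, define $[G]_2\in\mathcal X$ by
\begin{equation}\label{eq:coefficient}
\kappa_n\langle[G]_2,H\rangle=\int_{\Sn}G\,Q_H\,d\sigma
\qquad\text{for all }H\in\mathcal X.
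\end{equation}
Then $[Q_H]_2=H$, $[1]_2=0$, and $|[G]_2|\le\kappa_n^{-1}\|G\|_{L^1(\Sn)}$. For a function defined on a larger set, $[\,\cdot\,]_2$ refers to its restriction to $\Sn$.

The next bound is of the type used in \cite{ASW10,ALS13,DTW26}. We record it in a form whose constant does not depend on the solution.

\begin{lemma}\label{lem:remainder}
There is a constant $R_0$, depending only on $n$, with the following property. If $v$ is a solution in $B_2$ with $|f|\le2$, $0\in\Lambda(v)$, and $|v|\le L$ for some $L\ge1$, then
\[
\|v_r-Q_{[v_r]_2}\|_{L^\infty(B_2)}\le R_0
\qquad\text{for }0<r\le\frac1{8L}.
\]
\end{lemma}

\begin{proof}
The function $h=v-\Gamma*(\chi_{B_1}\Delta v)$ is harmonic and bounded by $C_nL$ in $B_1$, so $|D^3h|\le C_nL$ in $B_{1/2}$. Let $|x|\le2r$. By scaling,
\[
\int_{|y|<4r}\bigl|\Gamma(x-y)-\Gamma(-y)-D\Gamma(-y)\cdot x\bigr|\,dy\le C_nr^2,
\]
where for $n=2$ the two terms containing $\log r$ cancel. For $|y|\ge4r$, the function $x\mapsto\Gamma(x-y)$ differs from its second-order Taylor polynomial at $0$ by at most $C_nr^3|y|^{-n-1}$. The integral of this bound over $\{|y|\ge4r\}$ is $C_nr^2$. The matrix
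\[
H=\frac12D^2h(0)+\frac12\int_{4r<|y|<1}D^2\Gamma(-y)\,\Delta v(y)\,dy
\]
lies in $\mathcal X$. Since $v(0)=0$ and $Dv(0)=0$, we obtain
\[
\|v_r-Q_H\|_{L^\infty(B_2)}\le C_n(1+Lr)\le C_n.
\]
In particular $|[v_r]_2-H|\le C_n$, and the lemma follows.
\end{proof}

Let $0<\delta\le\frac14$. A solution $v$ in $B_2$ is called \emph{$\delta$-normalized} if $0\in\partial\Lambda(v)$ and
\begin{equation}\label{eq:normalized}
|f(x)-1|\le\delta|x|^\alpha\ \text{ in }B_2,
\qquad
\sup_{0<r\le1}\|v_r-Q_{[v_r]_2}\|_{L^\infty(B_2)}\le R_0.
\end{equation}
In that case $v_r$ is also $\delta$-normalized for $0<r\le1$. For $t\ge0$ and $\omega\in\Sn$, set
\[
A(t,\omega)=e^{2t}v(e^{-t}\omega),
\qquad
q(t)=[A(t,\cdot)]_2,
\qquad
\Lambda_t=\{\omega:e^{-t}\omega\in\Lambda(v)\}.
\]
We shall follow the two quantities
\begin{align*}
\Phi(t)&=\frac{n+2}2|q(t)|^2-\langle q(t),q'(t)\rangle,\\
\cW(t)&=\int_{\Sn}\Bigl(\frac12|\nabla_{\Sn}A|^2-\frac12|\partial_tA|^2-nA^2+A\Bigr)\,d\sigma.
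\end{align*}
The second is a version of the Weiss energy on a single sphere.

\begin{lemma}\label{lem:identities}
If $v$ is $\delta$-normalized, then $\Phi$ and $\cW$ are locally absolutely continuous on $[0,\infty)$, and for almost every $t$,
\begin{align}
\kappa_n\Phi'(t)&\le\int_{\Lambda_t}Q_{q(t)}\,d\sigma+|q(t)|e^{-\alpha t},
\label{eq:Phi}\\
\cW'(t)&\le-\|\partial_tA(t,\cdot)\|_{L^2(\Sn)}^2+e^{-2\alpha t}.
\label{eq:Weiss}
\end{align}
\end{lemma}

\begin{proof}
The profile $A$ belongs to $C^1\cap W^{2,2}_{\mathrm{loc}}$ on $(-\log2,\infty)\times\Sn$, which gives absolute continuity and justifies the computations below. In polar coordinates, \eqref{eq:level} becomes
\begin{equation}\label{eq:cylinder}
\partial_t^2A-(n+2)\partial_tA+\Delta_{\Sn}A+2nA=1-\chi_{\Lambda_t}+E,
\qquad|E|\le e^{-\alpha t}.
\end{equation}
When \eqref{eq:cylinder} is integrated against $Q_H$, the last two terms on the left cancel. Thus
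\[
q''-(n+2)q'=[E-\chi_{\Lambda_t}]_2.
\]
It follows that $\Phi'=-|q'|^2+\langle q,[\chi_{\Lambda_t}-E]_2\rangle$, and \eqref{eq:coefficient} gives \eqref{eq:Phi}.

An integration by parts on the sphere and \eqref{eq:cylinder} yield
\begin{align*}
\cW'&=\int_{\Sn}\partial_tA\,\bigl(1-\Delta_{\Sn}A-\partial_t^2A-2nA\bigr)\,d\sigma\\
&=\int_{\Sn}\partial_tA\,\bigl(\chi_{\Lambda_t}-E-(n+2)\partial_tA\bigr)\,d\sigma.
\end{align*}
Both $v$ and $Dv$ vanish on $\Lambda(v)$, so $\partial_tA=0$ on $\Lambda_t$. Young's inequality now gives \eqref{eq:Weiss}.
\end{proof}

\section{Flatness estimates near half-space solutions}\label{sec:flat}

This section shows that $\beta_v(0,r)$ decays like a power of $r$ once $v$ is close to a half-space solution. Regularity of flat free boundaries is classical \cite{Caf77,CKS00,ALS13}. Since we need a rate for sign-changing solutions with H\"older right-hand side, we include a proof. It proceeds by linearization, in the spirit of \cite{DeS11}.

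For $e\in\Sn$ and $b\in\R$, put
\[
P_{e,b}(x)=\frac12(x\cdot e-b)_+^2,
\qquad
\cF(v)=\inf_{e,b}\|v-P_{e,b}\|_{L^\infty(B_1)}.
\]
The functional $\cF$ is $1$-Lipschitz on $L^\infty(B_1)$.

\begin{lemma}\label{lem:strip}
Let $v$ be a solution in $B_1$ with $f\ge\frac12$ and $0\in\partial\Lambda(v)$. Suppose that $|v-P_{e,b}|\le\varepsilon$ in $B_1$, where $0<s:=\sqrt{17n\varepsilon}\le\frac14$. Then $|b|\le s$, and
\begin{equation}\label{eq:strip}
v>0\ \text{ in }B_{3/4}\cap\{x\cdot e>b+s\},
\qquad
v=0\ \text{ in }B_{3/4}\cap\{x\cdot e<b-s\}.
\end{equation}
In particular, $\beta_v(0,\frac12)\le C_n\sqrt\varepsilon$.
\end{lemma}

\begin{proof}
In the first set, $v\ge\frac12s^2-\varepsilon>0$. If $x$ lies in the second set, then $|v|\le\varepsilon<s^2/(16n)$ in $B_s(x)$, and Lemma~\ref{lem:basic}(ii) applies. The origin belongs to neither of these open sets, so $|b|\le s$. Hence $\Lambda(v)$ and $\{x\cdot e\le0\}$ coincide in $B_{1/2}\cap\{|x\cdot e|>2s\}$.
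\end{proof}

\begin{lemma}\label{lem:improvement}
There exist $\tau\in(0,\frac18)$ and $\eta\in(0,\frac1{272n})$, depending only on $n$, with the following property. If $v$ is a solution in $B_1$ with $0\in\partial\Lambda(v)$, and
\[
\cF(v)<\varepsilon\le\eta,
\qquad
\|f-1\|_{L^\infty(B_1)}\le\eta\varepsilon,
\]
then $\cF(v_\tau)<\varepsilon/2$.
\end{lemma}

\begin{proof}
The dimensional constant $\tau$ is fixed in Step~3. If no $\eta$ works, there are counterexamples $v^k$ with $\varepsilon_k\to0$ and $\|f^k-1\|_{L^\infty}=o(\varepsilon_k)$. Put $s_k=\sqrt{17n\varepsilon_k}$ and $P=\frac12(x_n)_+^2$. By Lemma~\ref{lem:strip}, after a rotation and a translation of length at most $s_k$, the functions $\phi^k=(v^k-P)/\varepsilon_k$ satisfy in $B_{2/3}$
\begin{equation}\label{eq:phi}
|\phi^k|\le1,
\qquad
\phi^k=0\ \text{ if }x_n\le-s_k,
\qquad
|\Delta\phi^k|\le o(1)\ \text{ if }x_n>s_k.
\end{equation}

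\emph{Step 1. Smallness in the transition strip.}
We claim that
\begin{equation}\label{eq:strip-small}
\mu_k:=\sup\{|\phi^k(x)|:x\in\overline B_{5/8},\ |x_n|\le s_k\}\longrightarrow0.
\end{equation}
Let the supremum be attained at $x^k$, let $\bar x^k$ be the projection of $x^k$ onto $\{x_n=0\}$, and set
\[
W^k(y)=s_k^{-2}v^k(\bar x^k+s_ky).
\]
On balls that exhaust $\R^n$, we have $|W^k-P|\le1$, and $W^k=0$ for $y_n\le-1$. By Lemma~\ref{lem:basic}(i), every subsequence has a further subsequence converging to a solution $W$ in $\R^n$, with right-hand side $1$, that has the same two properties.

Since $W-P$ and its Laplacian are bounded, so is its gradient. Thus $\partial_iW$ is bounded for $i<n$. It is also continuous, and harmonic wherever it is nonzero, so $|\partial_iW|$ is subharmonic. This function vanishes on a half-space, and the mean value inequality on large balls gives $\sup|\partial_iW|\le\frac12\sup|\partial_iW|$. Hence $W$ depends only on $y_n$. It is convex, vanishes for $y_n\le-1$, and is not identically zero, so $W=\frac12(y_n-b)_+^2$ for some $b$. The bound $|W-P|\le1$ forces $b=0$. Therefore $W^k\to P$ locally uniformly, and $\mu_k\le17n\sup_{\overline B_1}|W^k-P|\to0$.

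\emph{Step 2. The linearized problem.}
Write $x=(x',x_n)$, fix $z'\in\R^{n-1}$ with $|z'|\le\frac12$, and put $\xi=x_n-s_k$. For large $k$ the half-ball
\[
D=\{|x'-z'|^2+\xi^2<\tfrac1{100},\ \xi>0\}
\]
lies in $B_{5/8}$. In $D$, the function $\Psi=|x'-z'|^2+n\xi(1-\xi)$ satisfies $\Delta\Psi=-2$ and $\Psi\ge|x'-z'|^2+\xi^2$. By \eqref{eq:phi} and the maximum principle, $|\phi^k|\le100\Psi+\mu_k$ in $D$. Taking $x'=z'$, and using \eqref{eq:phi} and the definition of $\mu_k$ at the other points, we find
\[
|\phi^k(x)|\le100n\,(x_n)_++\mu_k\qquad\text{in }B_{1/2}.
\]
Together with \eqref{eq:strip-small} and interior estimates, this shows that a subsequence of $\phi^k$ converges uniformly in $B_{1/2}$. The limit $\phi$ is continuous, is bounded by $1$, vanishes for $x_n\le0$, and is harmonic for $x_n>0$.

\emph{Step 3. A better half-space solution.}
By odd reflection, there are $a_0\in\R$ and $a'\in\R^{n-1}$ such that
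\[
|\phi(x)-(x_n)_+(a_0+a'\cdot x')|\le C_*|x|^3\qquad\text{in }B_{1/4},
\]
where $C_*\ge1$ depends only on $n$. We take $\tau=1/(32C_*)$. Let $e^k$ be the unit vector in the direction of $(\varepsilon_ka',1)$, and let $P^k=P_{e^k,-\varepsilon_ka_0}$. Then $(P^k-P)/\varepsilon_k\to(x_n)_+(a_0+a'\cdot x')$ uniformly in $B_1$. Consequently,
\[
\tau^{-2}\|v^k-P^k\|_{L^\infty(B_{2\tau})}
\le(8C_*\tau+o(1))\varepsilon_k<\varepsilon_k/2
\]
for large $k$. The ball $B_{2\tau}$ contains the ball of radius $\tau$ about the original center, so $v^k$ is not a counterexample.
\end{proof}

From now on, $\tau$ and $\eta$ are the constants of Lemma~\ref{lem:improvement}.

\begin{lemma}\label{lem:flat}
If $v$ is $\eta^2$-normalized and $\cF(v)<\eta$, then
\[
\int_0^1\beta_v(0,r)\,\frac{dr}r\le C.
\]
\end{lemma}

\begin{proof}
Let $\mu=\max\{\frac12,\tau^\alpha\}<1$ and $\varepsilon_j=\eta\mu^j$. In $B_1$, the right-hand side of $v_{\tau^j}$ differs from $1$ by at most $\eta^2\tau^{j\alpha}\le\eta\varepsilon_j$. By induction, Lemma~\ref{lem:improvement} gives $\cF(v_{\tau^j})<\varepsilon_j$ for all $j\ge0$. Lemma~\ref{lem:strip} then yields $\beta_v(0,\tau^j/2)\le C_n\mu^{j/2}$, and \eqref{eq:beta-basic} covers the remaining radii.
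\end{proof}

\section{Uniform Dini bounds for the contact set}\label{sec:dini}

We now consider scales at which the solution is not flat. The first lemma disposes of very large quadratic coefficients. Its proof is the decay argument of \cite{ALS13}.

\begin{lemma}\label{lem:large}
There is $q_*\ge1$, depending only on $n$ and $\alpha$, such that every $\frac14$-normalized solution with $|q(0)|\ge q_*$ satisfies
\[
\int_0^1\beta_v(0,r)\,\frac{dr}r\le C.
\]
\end{lemma}

\begin{proof}
Set $r_k=2^{-k}$, $q_k=[v_{r_k}]_2$, and $a_k=(|\Lambda(v)\cap B_{r_k}|/|B_{r_k}|)^{1/2}$. In $\overline B_1$, write
\[
v_{r_k}=\frac{|x|^2}{2n}+h+\varphi,
\qquad
\varphi=\Gamma*\bigl(\chi_{B_1}(\Delta v_{r_k}-1)\bigr),
\]
so that $h$ is continuous in $\overline B_1$ and harmonic in $B_1$. Since $|\Delta v_{r_k}-1|\le\chi_{\Lambda(v_{r_k})}+r_k^\alpha$ in $B_1$,
\begin{equation}\label{eq:varphi}
\|\varphi\|_{L^\infty(B_1)}\le C_n,
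\qquad
\|\varphi\|_{W^{2,2}(B_1)}\le C_n(a_k+r_k^\alpha).
\end{equation}
The expansion of $h$ in spherical harmonics shows that $[h_r]_2$ does not depend on $r\in(0,1]$. Hence $q_{k+1}-q_k=[\varphi_{1/2}-\varphi]_2$, and the trace inequality gives
\begin{equation}\label{eq:q-step}
|q_{k+1}-q_k|\le C_n(a_k+r_k^\alpha).
\end{equation}

By \eqref{eq:normalized} and \eqref{eq:varphi}, the harmonic function $h-Q_{q_k}$ is bounded by $C_n$ in $B_1$. Thus $|D^2h-2q_k|\le C_n$ in $B_{1/2}$. In view of \eqref{eq:level}, we get $|D^2\varphi|\ge2|q_k|-C_n$ a.e.\ on $\Lambda(v_{r_k})\cap B_{1/2}$. Comparing with \eqref{eq:varphi}, we see that if $q_*$ is large and $|q_k|\ge q_*/2$, then
\begin{equation}\label{eq:a-step}
a_{k+1}\le\tfrac12(a_k+r_k^\alpha).
\end{equation}

Suppose that $|q_k|\ge q_*/2$ for $0\le k\le j$. Summing \eqref{eq:a-step} and using $a_0\le1$, we obtain $\sum_{k\le j+1}a_k\le2+\sum_{k\ge0}r_k^\alpha$. By \eqref{eq:q-step}, $|q_{j+1}-q_0|\le C$, with $C$ independent of $j$ and $q_*$. If $q_*\ge2C$, then $|q_{j+1}|\ge q_*/2$, and the induction continues for all $j$. Therefore $\sum_k\beta_v(0,r_k)\le\sum_ka_k^2\le C$, and \eqref{eq:beta-basic} completes the proof.
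\end{proof}

The second lemma gives the integral in \eqref{eq:Phi} a definite sign whenever the solution is almost homogeneous but not flat.

\begin{lemma}\label{lem:sign}
There is $\gamma\in(0,\frac14)$, depending only on $n$ and $\alpha$, with the following property. If $v$ is $\gamma$-normalized and
\[
|q(0)|\le q_*,
\qquad
\cF(v)\ge\frac\eta2,
\qquad
\int_0^{1/\gamma}\|\partial_tA(t,\cdot)\|_{L^2(\Sn)}^2\,dt\le\gamma,
\]
then $Q_{q(0)}\le-\frac1{4n}$ on $\Lambda_0$.
\end{lemma}

\begin{proof}
Otherwise there are solutions $v^k$ satisfying the hypotheses with $\gamma_k\to0$, and points $\omega^k\in\Sn$ such that
\[
v^k(\omega^k)=0,
\qquad
Q_{[v^k]_2}(\omega^k)>-\frac1{4n}.
\]
By \eqref{eq:normalized}, $|v^k|\le4q_*+R_0$ in $B_2$. Along a subsequence, $\omega^k\to\omega$, and $v^k$ converges in $C^1(\overline B_1)$ to a solution $v$ with right-hand side $1$.

The integral condition gives $x\cdot Dv=2v$ in $B_1$, so $v|_{B_1}$ extends to a solution in $\R^n$ that is homogeneous of degree two. Since $0\in\partial\Lambda(v^k)$, Lemma~\ref{lem:basic}(ii) gives $\|v\|_{L^\infty(B_1)}\ge1/(16n)$. Moreover $\cF(v)\ge\eta/2$. By Lemma~\ref{lem:classification}, there is $H\in\mathcal X$ such that
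\[
v=\frac{|x|^2}{2n}+Q_H\qquad\text{in }\overline B_1,
\]
and $H=[v]_2=\lim_k[v^k]_2$. Now $v(\omega)=0$ means that $Q_H(\omega)=-\frac1{2n}$, whereas the choice of $\omega^k$ gives $Q_H(\omega)\ge-\frac1{4n}$.
\end{proof}

We fix $\delta=\min\{\gamma,\eta^2\}$ and join the regimes.

\begin{proposition}[Uniform bound at a free boundary center]\label{prop:center}
Every $\delta$-normalized solution satisfies
\[
\int_0^1\beta_v(0,r)\,\frac{dr}r\le C.
\]
\end{proposition}

\begin{proof}
Define the stopping scale
\[
T=\inf\bigl\{t\ge0:|q(t)|\ge q_*\ \text{ or }\ \cF(v_{e^{-t}})\le\eta/2\bigr\}\in[0,\infty].
\]

\emph{Step 1. Scales after $T$.}
Suppose that $T<\infty$. By continuity, one of the two conditions holds at $t=T$. Lemma~\ref{lem:large} or Lemma~\ref{lem:flat}, applied to $v_{e^{-T}}$, gives
\[
\int_T^\infty\beta_v(0,e^{-t})\,dt\le C.
\]
Whether or not $T$ is finite, it remains to bound $\int_0^{T'}\beta_v(0,e^{-t})\,dt$ independently of $T'\in(0,T)$. We fix such a $T'$.

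\emph{Step 2. The exceptional scales.}
For $0\le t\le T'$, we have $|v_{e^{-t}}|\le4q_*+R_0$ and $|\Delta v_{e^{-t}}|\le2$ in $B_2$. Hence $\|v_{e^{-t}}\|_{C^1(\overline B_1)}\le C$. This bounds $A$, its first derivatives, $q$, and $q'$, so that
\begin{equation}\label{eq:bounded}
|\Phi(t)|+|\cW(t)|\le C\qquad\text{for }0\le t\le T'.
\end{equation}
Put $I(t)=\|\partial_tA(t,\cdot)\|_{L^2(\Sn)}^2$. Integrating \eqref{eq:Weiss}, we find $\int_0^{T'}I\,dt\le C$. Let $\mathcal B$ be the set of $t\in[0,T']$ for which
\[
t>T'-\frac1\gamma
\qquad\text{or}\qquad
\int_t^{t+1/\gamma}I(s)\,ds>\gamma.
\]
Chebyshev's inequality and Fubini's theorem give
\begin{equation}\label{eq:bad}
|\mathcal B|\le\frac1\gamma+\frac1{\gamma^2}\int_0^{T'}I\,dt\le C.
\end{equation}

\emph{Step 3. Decrease of the quadratic coefficient.}
If $t\in[0,T']\setminus\mathcal B$, then Lemma~\ref{lem:sign} applies to $v_{e^{-t}}$, whose profile is $A(t+\cdot,\cdot)$. It shows that $Q_{q(t)}\le-\frac1{4n}$ on $\Lambda_t$. If $t\in\mathcal B$, we use only $|Q_{q(t)}|\le q_*$ on $\Sn$. Thus \eqref{eq:Phi} implies
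\[
\kappa_n\Phi'(t)+\frac{\sigma(\Lambda_t)}{4n}
\le(q_*+1)\chi_{\mathcal B}(t)+q_*e^{-\alpha t}
\]
for almost every $t\in(0,T')$. By \eqref{eq:bounded} and \eqref{eq:bad},
\begin{equation}\label{eq:slices}
\int_0^{T'}\sigma(\Lambda_t)\,dt\le C.
\end{equation}
Choosing $Z=\emptyset$ in the definition of $\beta_v$, we have for $0\le t\le T'$
\begin{align*}
\beta_v(0,e^{-t})
&\le n\int_t^\infty e^{-n(s-t)}\sigma(\Lambda_s)\,ds\\
&\le n\int_t^{T'}e^{-n(s-t)}\sigma(\Lambda_s)\,ds+e^{-n(T'-t)}.
\end{align*}
We integrate over $(0,T')$ and apply \eqref{eq:slices} to conclude.
\end{proof}

It remains to pass to arbitrary centers and to keep track of the size of $g$.

\begin{proof}[Proof of Theorem~\ref{thm:dini}]
Set
\[
J=\frac L{|g(x)|}\ge1,
\qquad
r_1=\Bigl(\frac\delta{2J}\Bigr)^{1/\alpha}\le\frac18,
\qquad
r_0=\frac{r_1^3}{16J}.
\]
The radii in $[r_0/2,1]$ contribute at most $\log(2/r_0)\le C\log(2J)$ to \eqref{eq:dini}. Let $d\in[0,\infty]$ be the distance from $x$ to $B_2\cap\partial\Lambda(w)$. If $r\le\min\{d,1\}$, the ball $B_r(x)$ is contained in $\Lambda(w)$ or disjoint from it, and so $\beta_w(x,r)=0$. We may therefore assume that $d<r_0/2$.

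Choose $z\in\partial\Lambda(w)$ with $|z-x|=d$. Then $|g(z)-g(x)|\le Lr_1^\alpha\le|g(x)|/2$, so $L/|g(z)|\le2J$. The function
\[
y\longmapsto\frac{w(z+r_1y)}{g(z)\,r_1^2}
\]
is a solution in $B_2$ bounded by $2Jr_1^{-2}$. Its right-hand side $f(y)=g(z+r_1y)/g(z)$ satisfies $|f(y)-1|\le2Jr_1^\alpha|y|^\alpha=\delta|y|^\alpha$. By Lemma~\ref{lem:remainder}, its rescaling by the factor $r_1^2/(16J)=r_0/r_1$ is $\delta$-normalized. Proposition~\ref{prop:center} gives
\[
\int_0^{r_0}\beta_w(z,r)\,\frac{dr}r\le C.
\]
For $d<r<r_0/2$ we have $B_r(x)\subset B_{2r}(z)$. For $Z\in\mathcal Z$, the sets $x+Z$ and $z+Z$ differ at most by a slab of width $d$. Hence
\[
\beta_w(x,r)\le2^n\beta_w(z,2r)+C_n\frac dr.
\]
The integral of the right-hand side over $(d,r_0/2)$ with respect to $dr/r$ is at most $C$, which proves \eqref{eq:dini}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
We may assume that $|K|\le1$. Replacing $g(x+y)$ by $g(x)$ in \eqref{eq:even} changes the integrand by at most $L|y|^{\alpha-n}$, which is integrable in $B_1$. This settles the case $g(x)=0$.

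Let $g(x)\ne0$. Since $K$ is even with mean zero, its integral over every hemisphere vanishes. Thus $K(y/|y|)|y|^{-n}\chi_Z(y)$ has integral zero over each annulus centered at $0$, for every $Z\in\mathcal Z$. For $2^{-j-1}\le a<b\le2^{-j}$, it follows that
\[
\left|\int_{a<|y|<b}\frac{K(y/|y|)}{|y|^n}\,\chi_{\Lambda(w)}(x+y)\,dy\right|
\le C_n\beta_w(x,2^{-j}).
\]
By \eqref{eq:beta-basic} and Theorem~\ref{thm:dini},
\[
|g(x)|\sum_{j\ge0}\beta_w(x,2^{-j})
\le C|g(x)|\log\frac{2L}{|g(x)|}\le CL.
\]
This gives both the bound \eqref{eq:even} and the convergence as $\varepsilon\to0$.
\end{proof}

\section{Proof of the optimal regularity of the projected image}\label{sec:final}

Fix a nonnegative radial function $\zeta\in C_c^\infty(B_1)$ with integral one. For a function $U$, let $U^\varepsilon$ be its convolution with $\varepsilon^{-n}\zeta(\cdot/\varepsilon)$. The next lemma shows that one derivative is gained at a point where the coefficient of the contact force vanishes.

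\begin{lemma}\label{lem:potential}
Let $w$ and $g$ be as in Theorem~\ref{thm:dini}, and let $\ell\in\{0,1\}$. Suppose that $|U|\le L$ and $\Delta U=\psi g\chi_{\Lambda(w)}$ in $B_1$, where
\[
|\psi(y)-p(y)|\le L|y|^{\ell+\alpha},
\qquad
|p(y)|\le L|y|^\ell
\]
for some homogeneous polynomial $p$ of degree $\ell$. Then
\[
|D^{2+\ell}U^\varepsilon(0)|\le C(n,\alpha,L)
\qquad\text{for }0<\varepsilon<\tfrac12.
\]
\end{lemma}

\begin{proof}
In this proof $C$ may also depend on $L$. Write $F=\psi g\chi_{\Lambda(w)}\chi_{B_1}$. The function $U-\Gamma*F$ is harmonic and bounded by $C$ in $B_1$. It therefore suffices to bound
\[
\int_{B_1}D^{2+\ell}\Gamma^\varepsilon(-y)\,F(y)\,dy.
\]
In $B_\varepsilon$ we have $|D^{2+\ell}\Gamma^\varepsilon|\le C\varepsilon^{-n-\ell}$ and $|F|\le C\varepsilon^\ell$, so this ball contributes at most $C$. Outside it, $\Gamma^\varepsilon=\Gamma$ by the mean value property. There, replacing $\psi$ by $p$ changes the integrand by at most $C|y|^{\alpha-n}$. We are left with
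\[
\int_{\varepsilon<|y|<1}D^{2+\ell}\Gamma(-y)\,p(y)\,(g\chi_{\Lambda(w)})(y)\,dy.
\]
Each entry of the kernel $D^{2+\ell}\Gamma(-y)p(y)$ is even and homogeneous of degree $-n$. The entries of $D^{2+\ell}\Gamma$ are harmonic away from $0$ and homogeneous of degree $-n-\ell$, so they restrict to spherical harmonics of degree $2+\ell$. These are orthogonal to $p$ on $\Sn$. Hence the kernel has mean zero, and Corollary~\ref{cor:even} applies.
\end{proof}

We apply the lemma after freezing $D\Pi$ at a point. Freezing the tangential projection is also used, at the level of second derivatives, in \cite{Liu26}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\bu\in C^1(\Omega)$, it is enough to prove \eqref{eq:main}. The system is invariant under translations and dilations of the domain. Considering $\bu(x+\frac R6\,\cdot)$ for $x\in B_R(x_0)$, we may assume that $\bu$ is a solution in $B_6$ with values in $\mathcal K$ and $|D\bu|\le L$. We must bound $D^3(\Pi\circ\bu)$ in $B_1$. Constants now depend on $n$, $m$, $M$, $\mathcal K$, and $L$.

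\emph{Step 1. The scalar problem.}
Put $w=\rho\circ\bu$ and $\bN=\nu\circ\bu$. As $|\Delta\bu|\le C$, we have $\bu\in W^{2,p}(B_5)$ for every finite $p$, and
\begin{equation}\label{eq:holder}
\|\bu\|_{C^{1,1/2}(B_5)}+\|\bN\|_{C^{1,1/2}(B_5)}+\|g\|_{C^{0,1/2}(B_5)}\le C.
\end{equation}
The chain rule gives $\Delta w=g+\bN\cdot\Delta\bu$. Since $|\bN|=1$, the system \eqref{eq:system} yields
\begin{equation}\label{eq:reduced}
\Delta w=g\chi_{\{w\ne0\}},
\qquad
\Delta\bu=-\bN\,g\chi_{\Lambda(w)}
\qquad\text{a.e. in }B_5.
\end{equation}
Thus Lemma~\ref{lem:potential} is available, with $\alpha=\frac12$, about every center $x\in B_3$.

\emph{Step 2. Second derivatives.}
Apply the lemma with $\ell=0$ to the components of $\bu(x+\cdot)$, taking for $\psi$ the components of $-\bN(x+\cdot)$. We get $|D^2\bu^\varepsilon|\le C$ in $B_3$, and hence $|D^2\bu|\le C$ a.e.\ in $B_3$. Consequently, for $0<\varepsilon<\frac12$,
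\begin{equation}\label{eq:mollified}
|\bu^\varepsilon-\bu|\le C\varepsilon,
\qquad
|D\bu^\varepsilon|+|D^2\bu^\varepsilon|\le C,
\qquad
|D^3\bu^\varepsilon|\le\frac C\varepsilon
\qquad\text{in }B_1.
\end{equation}

\emph{Step 3. Tangential third derivatives.}
Fix $x\in B_1$, and let $S$ be the constant matrix $D\Pi(\bu(x))$. By \eqref{eq:reduced}, $\Delta(S\bu)=-S\bN\,g\chi_{\Lambda(w)}$, and $S\bN(x)=0$ by \eqref{eq:Pi}. Therefore \eqref{eq:holder} gives
\[
|S\bN(x+y)-S\,D\bN(x)y|\le C|y|^{3/2}\qquad\text{for }|y|<1.
\]
Lemma~\ref{lem:potential} with $\ell=1$ now yields
\begin{equation}\label{eq:tangential}
|D\Pi(\bu(x))\,\partial_{ijk}\bu^\varepsilon(x)|\le C
\qquad\text{for }x\in B_1,\ 0<\varepsilon<\tfrac12.
\end{equation}

\emph{Step 4. Conclusion.}
For small $\varepsilon$, the set $\bu^\varepsilon(B_1)$ lies in a fixed compact subset of $\cU$, and
\[
\partial_{ij}(\Pi\circ\bu^\varepsilon)
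=D^2\Pi(\bu^\varepsilon)[\partial_i\bu^\varepsilon,\partial_j\bu^\varepsilon]
+D\Pi(\bu^\varepsilon)\,\partial_{ij}\bu^\varepsilon.
\]
By \eqref{eq:Pi} and \eqref{eq:mollified}, the first term on the right is Lipschitz in $B_1$, uniformly in $\varepsilon$. The derivative of the second term in the direction $x_k$ is
\[
D^2\Pi(\bu^\varepsilon)[\partial_k\bu^\varepsilon,\partial_{ij}\bu^\varepsilon]
+\bigl(D\Pi(\bu^\varepsilon)-D\Pi(\bu)\bigr)\partial_{ijk}\bu^\varepsilon
+D\Pi(\bu)\,\partial_{ijk}\bu^\varepsilon.
\]
The first two summands are bounded by \eqref{eq:mollified}, and the third by \eqref{eq:tangential}. Hence $\|D^3(\Pi\circ\bu^\varepsilon)\|_{L^\infty(B_1)}\le C$. Since $\Pi\circ\bu^\varepsilon\to\Pi\circ\bu$ uniformly, the same bound holds for $\Pi\circ\bu$.
\end{proof}

\begin{remark}
The proof uses neither minimality nor the constraint $\bu(\Omega)\subset\overline M$. Theorem~\ref{thm:main} therefore also covers solutions of \eqref{eq:system} that cross $\partial M$; compare the leaky maps in the appendix of \cite{FKS24}. Since no lower bound on $|g|$ enters, the estimate is uniform near zeros of $D\bu$ and near flat or saddle points of the obstacle.
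\end{remark}

\begin{thebibliography}{CFLW26}

\bibitem[ALS13]{ALS13}
J.~Andersson, E.~Lindgren, and H.~Shahgholian,
\emph{Optimal regularity for the no-sign obstacle problem},
Comm. Pure Appl. Math. \textbf{66} (2013), 245--262.

\bibitem[ASW10]{ASW10}
J.~Andersson, H.~Shahgholian, and G.~S.~Weiss,
\emph{Uniform regularity close to cross singularities in an unstable free boundary problem},
Comm. Math. Phys. \textbf{296} (2010), 251--270.

\bibitem[BC93]{BC93}
A.~L.~Bertozzi and P.~Constantin,
\emph{Global regularity for vortex patches},
Comm. Math. Phys. \textbf{152} (1993), 19--28.

\bibitem[Caf77]{Caf77}
L.~A.~Caffarelli,
\emph{The regularity of free boundaries in higher dimensions},
Acta Math. \textbf{139} (1977), 155--184.

\bibitem[Caf98]{Caf98}
L.~A.~Caffarelli,
\emph{The obstacle problem revisited},
J. Fourier Anal. Appl. \textbf{4} (1998), 383--402.

\bibitem[CKS00]{CKS00}
L.~A.~Caffarelli, L.~Karp, and H.~Shahgholian,
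\emph{Regularity of a free boundary with application to the Pompeiu problem},
Ann. of Math. (2) \textbf{151} (2000), 269--292.

\bibitem[CN13]{CN13}
J.~Cheeger and A.~Naber,
\emph{Quantitative stratification and the regularity of harmonic maps and minimal currents},
Comm. Pure Appl. Math. \textbf{66} (2013), 965--990.

\bibitem[CFL22]{CFL22}
S.~Chen, Y.~Feng, and Y.~Li,
\emph{A note on the singular set of the no-sign obstacle problem},
preprint, 2022.

\bibitem[CFLW26]{CFLW26}
S.~Chen, Y.~Feng, Y.~Li, and X.~Wang,
\emph{The singular set of the superconductivity free boundary problem},
arXiv:2604.23682, 2026.

\bibitem[DeS11]{DeS11}
D.~De~Silva,
\emph{Free boundary regularity for a problem with right hand side},
Interfaces Free Bound. \textbf{13} (2011), 223--238.

\bibitem[DTW26]{DTW26}
L.~Du, X.~Tang, and C.~Wang,
\emph{Optimal regularity of solutions to a singular cooperative system},
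arXiv:2609.13604, 2026.

\bibitem[Duz87]{Duz87}
F.~Duzaar,
\emph{Variational inequalities and harmonic mappings},
J. Reine Angew. Math. \textbf{374} (1987), 39--60.

\bibitem[DF86]{DF86}
F.~Duzaar and M.~Fuchs,
\emph{Optimal regularity theorems for variational problems with obstacles},
Manuscripta Math. \textbf{56} (1986), 209--234.

\bibitem[EG15]{EG15}
L.~C.~Evans and R.~F.~Gariepy,
\emph{Measure theory and fine properties of functions},
revised ed., CRC Press, Boca Raton, FL, 2015.

\bibitem[FGKS26]{FGKS26}
A.~Figalli, A.~Guerra, S.~Kim, and H.~Shahgholian,
\emph{Constraint maps: insights and related themes},
La Matematica \textbf{5} (2026); arXiv:2506.23608.

\bibitem[FKS24]{FKS24}
A.~Figalli, S.~Kim, and H.~Shahgholian,
\emph{Constraint maps with free boundaries: the obstacle case},
Arch. Ration. Mech. Anal. \textbf{248} (2024), 36~pp.

\bibitem[FS19]{FS19}
A.~Figalli and J.~Serra,
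\emph{On the fine structure of the free boundary for the classical obstacle problem},
Invent. Math. \textbf{215} (2019), 311--366.

\bibitem[Fre72]{Fre72}
J.~Frehse,
\emph{On the regularity of the solution of a second order variational inequality},
Boll. Un. Mat. Ital. (4) \textbf{6} (1972), 312--315.

\bibitem[Gia83]{Gia83}
M.~Giaquinta,
\emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems},
Annals of Mathematics Studies, vol.~105, Princeton University Press, Princeton, NJ, 1983.

\bibitem[Hil72]{Hil72}
S.~Hildebrandt,
\emph{On the regularity of solutions of two-dimensional variational problems with obstructions},
Comm. Pure Appl. Math. \textbf{25} (1972), 479--496.

\bibitem[IMN17]{IMN17}
E.~Indrei, A.~Minne, and L.~Nurbekyan,
\emph{Regularity of solutions in semilinear elliptic theory},
Bull. Math. Sci. \textbf{7} (2017), 177--200.

\bibitem[Liu26]{Liu26}
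Y.~Liu,
\emph{The sharp $C^{1,1}$ target threshold for minimizing constraint maps},
arXiv:2609.08952, 2026.

\bibitem[MOV09]{MOV09}
J.~Mateu, J.~Orobitg, and J.~Verdera,
\emph{Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings},
J. Math. Pures Appl. (9) \textbf{91} (2009), 402--431.

\bibitem[Mon03]{Mon03}
R.~Monneau,
\emph{On the number of singularities for the obstacle problem in two dimensions},
J. Geom. Anal. \textbf{13} (2003), 359--389.

\bibitem[PSU12]{PSU12}
A.~Petrosyan, H.~Shahgholian, and N.~Uraltseva,
\emph{Regularity of free boundaries in obstacle-type problems},
Graduate Studies in Mathematics, vol.~136, American Mathematical Society, Providence, RI, 2012.

\bibitem[Sch77]{Sch77}
D.~G.~Schaeffer,
\emph{Some examples of singularities in a free boundary},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 133--144.

\bibitem[Tom72]{Tom72}
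F.~Tomi,
\emph{Variationsprobleme vom Dirichlet-Typ mit einer Ungleichung als Nebenbedingung},
Math. Z. \textbf{128} (1972), 43--74.

\bibitem[Wei99]{Wei99}
G.~S.~Weiss,
\emph{A homogeneity improvement approach to the obstacle problem},
Invent. Math. \textbf{138} (1999), 23--50.

\end{thebibliography}
\end{document}
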